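# An Enriques Criterion for Compact Kähler Threefolds

Claude

*Autonomous unpublished manuscript*

## Introduction

A projective surface is ruled as soon as its plurigenera $P_4$ and $P_6$ vanish. This is the precise form of Enriques' $P_{12}$ criterion. It cannot be improved, because the canonical class of a minimal surface of Kodaira dimension $0$ can have order $4$ or $6$.

In dimension three, the vanishing of *all* plurigenera implies uniruledness. Miyaoka and Mori proved this for projective threefolds. Campana and Peternell [CP00, 2.6 and 8.1] proved it for Kähler threefolds which are not both simple and non-Kummer, and this exception was later removed ([DP03], [Br06], [HP16]). Recent preprints treat all dimensions: [OA26a] gives Kähler abundance under logarithmic Iitaka subadditivity, and [OA26b] gives a uniform pluricanonical degree in each dimension for projective varieties.

In this paper we determine exactly which plurigenera have to be tested in dimension three. In particular:

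*A compact Kähler threefold is uniruled if and only if $P_1=\dots=P_{66}=0$, and $66$ cannot be lowered.*

To our knowledge this is new also for projective threefolds. For these, the earlier effective results are as follows.

(a) If $\kappa=3$, then $P_{12}>0$ by J. A. Chen and M. Chen [CC10].

(b) If $\kappa=0$, the possible orders of the canonical class were determined by Beauville, Kawamata, Morrison and Machida–Oguiso ([Be83], [Ka86], [Mr86], [MO98]).

(c) If $\kappa=2$, Ringler's preprint [Ri07] states that $|48K|$ defines the Iitaka fibration. We could not follow its reduction to geometrically ruled bases and do not use it. For irregular threefolds see also [LW26].

(d) If $\kappa=1$, Fujino and Mori [FM00] proved that a uniform $|mK|$ defines the Iitaka fibration. H.-K. Chen [Ch17] made this explicit, with a bound of several thousand.

We use (a) and (b). Our work is to show that the cases $\kappa=1,2$ require no integers beyond those already forced by (b). The results are stated in sect. 2 and proved in sections 3–7.

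## 1. Examples and basic notions

**1.1 Notation.** We write $P_m(X)=h^0(X,mK_X)$ and $q(X)=h^1(X,\mathcal O_X)$. With $\varphi$ denoting Euler's function, put
$$\mathcal I=\{m\ge1:\varphi(m)\le20\}\setminus\{60\}.$$
Explicitly, $\mathcal I$ consists of $1,2,\dots,22$ and
$$24,\,25,\,26,\,27,\,28,\,30,\,32,\,33,\,34,\,36,\,38,\,40,\,42,\,44,\,48,\,50,\,54,\,66.$$
A *minimal threefold* is a projective $\mathbf Q$-factorial threefold with terminal singularities and $K$ nef. Its singular set is finite.

**1.2 Examples.** (1) For every $m\in\mathcal I$ there is a projective K3 surface $Y$ with an automorphism $g$ of order $m$ which multiplies the 2-form by a primitive $m$-th root of unity [MO98]. Let $g$ act on an elliptic curve $E$ by a translation of order $m$. Then $X_m=(Y\times E)/\langle g\rangle$ is smooth and not uniruled, and $P_n(X_m)\ne0$ if and only if $m\mid n$.

(2) Enriques' number $12$ also fails in Kodaira dimension $2$. Let $Y\subset\mathbf P(1,1,2,5)$ be the surface of general type $x_0^{10}+x_1^{10}+x_2^5+x_3^2=0$. Its diagonal symmetry group $G\simeq(\mathbf Z/10)^2$ has quotient $\mathbf P^2$, with branching orders $10,10,5,2$ along four lines. Let $G$ act on $E$ by the translations of order dividing $10$. Then $X=(Y\times E)/G$ has $\kappa=2$ and
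$$P_m(X)=h^0\big(\mathbf P^2,\mathcal O(m-2\lceil m/10\rceil-\lceil m/5\rceil-\lceil m/2\rceil)\big).$$
So $P_{12}(X)=0$.

**1.3 Known results.** We shall use the following.

(a) A non-uniruled projective threefold is birational to a minimal threefold. The latter has the same plurigenera and semi-ample canonical divisor ([Mo88], [Mi88], [Ka92]).

(b) A minimal threefold of general type has $P_{12}>0$ [CC10, Theorem 1.1].

(c) If a minimal threefold has $K\sim_{\mathbf Q}0$, then $mK\sim0$ for some $m\in\mathcal I$ [MO98, Corollary 5].

(d) (Kollár [Ko86], [Ko95, 10.15].) Let $h:X\to Z$ be a surjective morphism from a minimal threefold to a projective variety. Let $D$ be a Weil divisor with $D-K_X\equiv h^*H+N$, where $H$ is a $\mathbf Q$-Cartier $\mathbf Q$-divisor and $N$ is a semi-ample $\mathbf Q$-divisor. Then the sheaves $R^jh_*\mathcal O(D)$ are torsion free. If $H$ is ample, they have no higher cohomology.

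To obtain (d) from the smooth case, use the divisor $K_{\tilde X}+\lceil\pi^*(D-K_X)\rceil$ on a log resolution $\pi:\tilde X\to X$. Its derived direct image is $\mathcal O(D)$.

**1.4 The Iitaka fibration.** Let $X$ be a minimal threefold with $\kappa(X)=1$ or $2$, and let $f:X\to S$ be its Iitaka fibration. The base $S$ is a smooth curve or a surface with quotient singularities [Na88]. The general fiber $F$ is smooth, and $K_F$ has finite order $b\in\{1,2,3,4,6\}$.

Choose a rational $b$-canonical form $\theta$ on $X$ which has no zeroes or poles on the generic fiber. A multiple of $\operatorname{div}\theta$ differs from a pull-back by the divisor of a rational function. This function has no horizontal zeroes or poles, so it comes from $S$. Hence
$$\operatorname{div}\theta=b\,f^*A$$
for an ample $\mathbf Q$-divisor $A$ on $S$. Consequently, for all $k\in\mathbf Z$,
$$f_*\mathcal O(kK_X)=\begin{cases}\mathcal O_S(\lfloor kA\rfloor)&\text{if } b\mid k,\\ 0&\text{otherwise.}\end{cases}\tag{1.4.1}$$

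The next lemma is a standard use of the Fourier–Mukai transform, in the manner of Chen and Hacon [CH02].

**1.5 Lemma.** *In the situation of (1.4), if $q(S)>0$, then $P_{12}(X)>0$.*

**Proof.** Since $S$ has rational singularities, its Albanese map is a morphism. Let $h:X\to\operatorname{Alb}(S)$ be the composition with $f$, and put $\mathcal G=h_*\mathcal O(12K_X)$. A component of a general fiber of $h$ is a smooth curve or surface with nef canonical bundle, so it has $P_{12}>0$. Thus $\mathcal G\neq0$.

For $H$ ample on $\operatorname{Alb}(S)$ and $\varepsilon>0$ small and rational, $11K_X-\varepsilon h^*H$ is semi-ample. By (1.3.d), $\mathcal G\otimes\xi$ has no higher cohomology for any $\xi\in\operatorname{Pic}^0(\operatorname{Alb}S)$. If $P_{12}(X)=0$, then $\chi(\mathcal G)=0$, so all cohomology of all $\mathcal G\otimes\xi$ vanishes. By Mukai's theorem [Mu81] this forces $\mathcal G=0$, a contradiction. ∎

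## 2. Statement of the main results

**2.1 Theorem.** *A connected compact Kähler threefold $X$ is uniruled if and only if $P_m(X)=0$ for all $m\in\mathcal I$.*

Call a set $\Sigma$ of positive integers a *test set* if every compact Kähler threefold with $P_m=0$ for all $m\in\Sigma$ is uniruled.

**2.2 Corollary.** *$\Sigma$ is a test set if and only if every element of $\mathcal I$ divides an element of $\Sigma$. In particular:*

(i) *$\{1,\dots,N\}$ is a test set if and only if $N\ge66$.*

(ii) *$\{26,28,30,32,34,36,38,40,42,44,48,50,54,66\}$ is a test set, and no proper subset of it is one.*

(iii) *$\{m\}$ is a test set if and only if $2^5\cdot3^3\cdot5^2\cdot7\cdot11\cdot13\cdot17\cdot19$ divides $m$.*

We also obtain finite forms of [CP00, 2.7] and of the criterion of Kollár, Miyaoka and Mori [KMM92] for rational connectedness.

**2.3 Corollary.** *Let $X$ be a compact Kähler threefold with $P_m(X)=0$ for all $m\in\mathcal I$.*

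(i) *If $h^{2,0}(X)>0$, for instance if $X$ is not projective, then all holomorphic 2-forms on $X$ are pull-backs under one meromorphic map to a surface.*

(ii) *If $q(X)=0$ and $H^0(X,S^2\Omega_X^2)=0$, then $X$ is rationally connected.*

**2.4 Problem.** Corollary 2.2 is optimal for the class of all compact Kähler threefolds. We do not determine the test sets for the smaller class of threefolds carrying a 2-form. Does $P_{12}$ suffice there?

We now outline the proof of (2.1). By Lin's algebraic approximation theorem it suffices to treat projective threefolds (sect. 6). By (1.3) only $\kappa=1,2$ remain. In both cases we use an inequality between the numbers $\chi(mK_X)$ for $m\le12$ (sect. 3).

If $\kappa=1$, the problem is to round a $\mathbf Q$-divisor on $\mathbf P^1$. This is elementary unless the divisor has exactly two fractional coefficients. That case is settled by the inequality if $q(F)=0$, and by the local monodromy if $q(F)>0$ (sect. 4).

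If $\kappa=2$ and $q(X)=0$, the inequality produces a class in some $H^1(X,mK_X)$, and the Weierstrass coefficients turn it into a pluricanonical form. If $q(X)>0$, we are led to invariant pluricanonical forms on a surface (sections 5 and 7).

## 3. An inequality from Riemann–Roch

The following is a variant of the key inequality of [CC10], which is likewise derived from Reid's formula. Their inequality involves $\chi(13K)$, which would not suit our purpose.

**3.1 Proposition.** *Let $X$ be a minimal threefold. Put $\chi=\chi(\mathcal O_X)$ and $\chi_m=\chi(X,\mathcal O(mK_X))$. Then*
$$3\chi_5+7\chi_6+3\chi_8+\chi_{10}+\chi_{12}\ \ge\ \chi+20\chi_2+7\chi_3+\chi_7+4\chi_{11}.$$

**Proof.** Put $B(x)=\frac12\{x\}(1-\{x\})$, where $\{x\}$ is the fractional part. Reid's plurigenus formula [Re87, §10] provides finitely many pairs $(r_Q,x_Q)$, with $r_Q$ a positive integer and $0<x_Q\le\frac12$, such that for $j\ge1$
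$$\chi_{j+1}-\chi_j+2\chi=\tfrac12j^2K_X^3+\sum_Qr_QB(jx_Q).\tag{3.1.1}$$
Moreover $\chi_1=-\chi$. Put
$$(c_1,\dots,c_{11})=(-17,3,10,10,7,0,1,-2,-2,-3,1),\qquad\Phi(x)=\sum_{j=1}^{11}c_jB(jx).$$
Then $\sum c_j=8$ and $\sum j^2c_j=0$. Multiply (3.1.1) by $c_j$ and sum over $j$. This shows that the left side of the asserted inequality minus its right side equals $\sum_Qr_Q\Phi(x_Q)$. So it suffices to prove $\Phi\ge0$ on $[0,\frac12]$.

Since $\sum j^2c_j=0$, the continuous function $\Phi$ is piecewise linear. It starts at $\Phi(0)=0$ with slope $\frac12\sum jc_j=24$. At a fraction with exact denominator $n$ the slope jumps by $\sum_{n\mid j}jc_j$. For $n=3,\dots,11$ these jumps are
$$12,\ 24,\ 5,\ 0,\ 7,\ -16,\ -18,\ -30,\ 11.$$
This gives the following values at the break points.

| $x$ | 1/11 | 1/10 | 1/9 | 1/8 | 1/7 | 2/11 | 1/5 | 2/9 | 1/4 | 3/11 |
|---|---|---|---|---|---|---|---|---|---|---|
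| $\Phi$ | 24/11 | 5/2 | 23/9 | 19/8 | 13/7 | 1 | 4/5 | 2/3 | 0 | 0 |

| $x$ | 2/7 | 3/10 | 1/3 | 4/11 | 3/8 | 2/5 | 3/7 | 4/9 | 5/11 | 1/2 |
|---|---|---|---|---|---|---|---|---|---|---|
| $\Phi$ | 1/7 | 2/5 | 0 | 0 | 1/8 | 0 | 0 | 1/9 | 0 | 0 |

All of them are non-negative. ∎

## 4. Case $\kappa=1$

**4.1 Theorem.** *A minimal threefold $X$ with $\kappa(X)=1$ has $P_m(X)>0$ for some $m\in\mathcal I$.*

Throughout this section we suppose that $P_m(X)=0$ for all $m\in\mathcal I$, and we use the notation of (1.4). By (1.5), $S=\mathbf P^1$. So by (1.4.1),
$$\deg\lfloor mA\rfloor<0\quad\text{whenever } m\in\mathcal I\text{ and } b\mid m.\tag{$*$}$$
As in [FM00] and [Ch17], we start from the canonical bundle formula.

**(4.2) Local invariants.** Let $P\in S$, with local parameter $t$. We write

- $a_P$ for the coefficient of $A$ at $P$,
- $u_P$ for the exact denominator of $ba_P$,
- $c_P\in(0,1]$ for the log canonical threshold of $f^*P$,

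and we put $\beta_P=a_P+c_P$.

For a prime divisor $D$ over $X$ lying above $P$, put $u(D)=\operatorname{ord}_Dt$ and $k(D)=\frac1b\operatorname{ord}_D\theta$. The discrepancy of $D$ is $k(D)-a_Pu(D)$. It is non-negative, and it is zero if $D$ is a component of the fiber. By the definition of $c_P$,
$$\beta_P=\min_D\frac{k(D)+1}{u(D)}.$$
If $D$ is a component of the fiber, then $ba_Pu(D)=\operatorname{ord}_D\theta$ is an integer, so $u_P\mid u(D)$. Hence
$$c_P\le1/u_P.\tag{4.2.1}$$
If $D$ attains the minimum, then $c_Pu(D)\ge1$, and therefore
$$u_P\le u(D).\tag{4.2.2}$$

The moduli part $A-K_S-\sum(1-c_P)P$ has non-negative degree [Am04, Theorem 0.1]. With (4.2.1) we obtain
$$\deg A\ \ge\ \delta:=-2+\sum_P(1-1/u_P).$$

**(4.3) Reduction to two points.** Suppose $\delta>0$. Then $\delta\ge1/42$, as in Hurwitz's theorem. The fractional part of $48a_P$ is at most $1-1/u_P$. Thus
$$\deg\lfloor48A\rfloor\ge48\delta-(\delta+2)>-1,$$
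contradicting $(*)$.

So $\delta\le0$. Suppose that at least three of the $u_P$ exceed $1$. Then they form one of the systems
$$(2,2,u),\ (2,3,3),\ (2,3,4),\ (2,3,5),\ (2,3,6),\ (3,3,3),\ (2,2,2,2),\ (2,4,4).$$
Put $m=4b$ in the last case and $m=6b$ in the others. Then $m\in\mathcal I$, and $mA$ has positive degree and at most one non-integral coefficient. This again contradicts $(*)$.

Hence there are two points $P_1,P_2$ outside which $bA$ is integral. We write $a_i,u_i,c_i,\beta_i$ for their invariants. The divisor $bu_iA$ has at most one non-integral coefficient, so $(*)$ gives
$$bu_1\notin\mathcal I,\qquad bu_2\notin\mathcal I.\tag{4.3.1}$$

**(4.4) $F$ is a K3 or an Enriques surface.** By (1.3.d), $R^1f_*\mathcal O(kK_X)=0$ for all $k\in\mathbf Z$. In particular $q(X)=0$. Since $P_1(X)=0$, we get $\chi(\mathcal O_X)\ge1$.

Let $2\le m\le12$. Then $H^0(X,mK_X)=0$ by assumption, and $H^3(X,mK_X)=0$ by Serre duality. If $b\mid m$, then $\deg\lfloor mA\rfloor\ge-1$, since at most two coefficients are rounded. So in all cases
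$$H^1(X,mK_X)=H^1(S,f_*\mathcal O(mK_X))=0.$$
Thus $\chi_m=h^2(X,mK_X)\ge0$. By (3.1), $\chi_m>0$ for some such $m$. For this $m$, Serre duality gives
$$0\neq H^1(X,(1-m)K_X)=H^1\big(S,f_*\mathcal O((1-m)K_X)\big).$$
Hence $b\mid m-1$ and $\deg\lceil(m-1)A\rceil\ge2$. It follows that $\deg\lfloor(m-1)A\rfloor\ge0$, contradicting $(*)$.

It remains to treat abelian and bielliptic fibers. The description of $\beta_P$ by Néron models in the next proof is in the spirit of Halle and Nicaise [HN11].

**4.5 Lemma.** *Let $F$ be abelian or bielliptic, and let $P\in S$. Then either $bu_P\in\mathcal I$, or $N_P\beta_P\in\mathbf Z$ for some $N_P\in\{4,6\}$ divisible by $b$.*

**Proof.** (1) Let $\mathbf K$ be the field of germs of meromorphic functions at $P$. Write $\theta=\omega\otimes(dt/t)^b$. Let $Z\to X_{\mathbf K}$ be the étale $\mu_b$-cover on which $\omega$ has a $b$-th root $\eta$. Then $Z$ is a torsor under an abelian surface $J$ over $\mathbf K$. We may regard $\eta$ as an invariant 2-form on $J$.

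Let $T$ be the local monodromy on $H^1(Z_t,\mathbf Z)$, and let $n$ be the order of its semisimple part. The characteristic polynomial of $T$ has degree $4$ and is a product of cyclotomic polynomials, so $n\le12$.

After the base change $t=\tau^n$ the monodromy is unipotent, and $J$ has semi-abelian reduction. Let $\eta_0$ generate the invariant 2-forms on the Néron model, and write $\eta=\tau^\ell\cdot(\text{unit})\cdot\eta_0$. The $L^2$ norm of $\eta_0$ on the fibers, and its inverse, are bounded by a power of $-\log|\tau|$ [FC90, V.4].

By (4.2), $\beta_P$ is the supremum of those $s$ for which $|t|^{-2s}|\theta|^{2/b}$ is integrable near the fiber over $P$. Integrating first along the fibers, we find
$$\beta_P=\ell/n.$$

The invariant 1-forms on the Néron model form the Hodge subbundle of Deligne's canonical extension. Let $\lambda_1,\lambda_2$ be the eigenvalues of $\tau\mapsto e^{2\pi i/n}\tau$ on the fiber of this subbundle at $\tau=0$. Then the eigenvalues of $T$ are $\lambda_1^{\pm1},\lambda_2^{\pm1}$. Since $\eta$ is Galois invariant,
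$$e^{2\pi i\beta_P}\lambda_1\lambda_2=1.\tag{4.5.1}$$

(2) We claim that $u_P\le n$ if $\lambda_1,\lambda_2\ne1$.

The absolute Galois group of $\mathbf K$ is $\hat{\mathbf Z}$. So $H^1(\mathbf K,J_{\rm tors})$ is the cokernel of $T-1$ on $H_1(Z_t,\mathbf Z)\otimes\mathbf Q/\mathbf Z$. This cokernel is zero, because $T-1$ is invertible over $\mathbf Q$. The group $H^1(\mathbf K,J)$ is a quotient of it, hence $Z\simeq J$.

The identity component of the special fiber of the Néron model is a divisor along which $t$ has order $n$ and $\eta\wedge d\tau/\tau$ has order $\ell-1$. Its valuation restricts to $e\cdot\operatorname{ord}_D$ for a divisor $D$ over $X$ and an integer $e\ge1$. The ramification formula gives $e\,u(D)=n$ and $e(k(D)+1)=\ell$. So $D$ attains the minimum $\beta_P$, and (4.2.2) yields $u_P\le n$.

(3) Let $b\le2$. If $\lambda_1,\lambda_2\neq1$, then $u_P\le12$ by (2), and $bu_P\in\mathcal I$. If, say, $\lambda_1=1$, then $\lambda_2+\lambda_2^{-1}$ is an integer. So $\lambda_2\in\mu_4\cup\mu_6$, and (4.5.1) gives the second alternative.

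(4) Let $b\ge3$. The deck group $\mu_b$ commutes with $T$ and splits $H^1(Z_t,\mathbf Q)=V_1\oplus V_2$. Here $V_1=H^1(F,\mathbf Q)$ has rank $2$, and $V_2$ is one-dimensional over $\mathbf Q(\mu_b)$. Number the $\lambda_i$ accordingly. Then $\lambda_1\in\mu_4\cup\mu_6$, and $\lambda_2\in\mu_N$ with $N=\operatorname{lcm}(2,b)\in\{4,6\}$.

Replacing $\theta$ by $t\theta$ leaves $u_P$ unchanged and adds $1/b$ to $\beta_P$, so it does not affect the assertion. It multiplies $\lambda_2$ by a primitive $b$-th root of unity. We may therefore assume that $\lambda_2\ne1$, and that $\lambda_2=-1$ if $b=6$.

If $\lambda_1=1$, then $N\beta_P\in\mathbf Z$ by (4.5.1). Otherwise (2) gives $u_P\le12$, and even $u_P\le6$ if $b=6$. In each of these cases $bu_P\in\mathcal I$. ∎

**(4.6) End of the proof of (4.1).** By (4.3.1), the second alternative of (4.5) holds at $P_1$ and at $P_2$. Let $N$ be the smallest of the numbers $4,6,12$ which is divisible by $b$ and makes $N\beta_1$ and $N\beta_2$ integers. If $b\ge3$, then $N=\operatorname{lcm}(2,b)$. If $N=12$, then $b\le2$ and neither $b\beta_1$ nor $b\beta_2$ is an integer.

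Put $A_0=A+c_1P_1+c_2P_2$. Then $NA_0$ is integral and has positive degree. If $Nc_1\le\frac12$ and $Nc_2\le\frac12$, then
$$\lfloor2NA\rfloor\ge2NA_0-P_1-P_2.$$
The right side has degree $\ge0$, and $2N\in\{8,12,24\}$. This contradicts $(*)$.

So we may assume $Nc_1>\frac12$. By (4.2.1),
$$\tfrac12<Nc_1\le N/u_1,$$
and in particular $u_1<2N$. Comparing with (4.3.1) and the list in (1.1), we are left with two possibilities.

(a) $b=N=6$ and $u_1=10$. Then $6c_1=6\beta_1-6a_1$ has exact denominator $10$ and lies in $(\frac12,\frac35]$. There is no such number.

(b) $b\le2$, $N=12$ and $u_1=23$. Then $12c_1=12\beta_1-12a_1$ is a multiple of $\frac1{23}$ lying in $(\frac12,\frac{12}{23}]$. So $c_1=\frac1{23}$, and
$$b\beta_1=ba_1+\tfrac b{23}\in\tfrac1{23}\mathbf Z\cap\tfrac1{12}\mathbf Z=\mathbf Z.$$
This contradicts $N=12$. ∎

## 5. Case $\kappa=2$

**5.1 Theorem.** *A minimal threefold $X$ with $\kappa(X)=2$ has $P_m(X)>0$ for some $m\in\mathcal I$.*

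We keep the notation of (1.4). Now $F$ is an elliptic curve and $b=1$.

**5.2 Lemma.** *Let $m\ge2$. Then $\chi_m=P_m(X)-h^1(X,mK_X)$. If $H^1(X,mK_X)\ne0$, then $P_{4m}(X)>0$ or $P_{6m}(X)>0$.*

**Proof.** By (1.3.d), $H^j(X,mK_X)=H^0(S,R^jf_*\mathcal O(mK_X))$, and the sheaves $R^jf_*\mathcal O(mK_X)$ are torsion free. They vanish for $j\ge2$, which gives the first claim.

Remove a finite set from $S$ so that, over the complement $S^\circ$, both $S$ and $X$ are smooth, $f$ is flat, and $R^1f_*\mathcal O(mK_X)$ is invertible. By relative duality and (1.4.1),
$$R^1f_*\mathcal O(mK_X)\simeq\mathcal O(K_S+\lceil(m-1)A\rceil)\quad\text{on }S^\circ.$$

Over a general curve in $S$ the map $f$ is a relatively minimal elliptic surface. So Kodaira's formula holds in codimension one:
$$A=K_S+L+\sum(1-1/n_i)\Gamma_i.$$
Here the $n_i$ are the multiplicities of the multiple fibers, and $L$ is an integral divisor with $\mathcal O(L)\simeq f_*\omega_{X/S}$ on $S^\circ$. The Weierstrass coefficients $g_2,g_3$ of the Jacobian fibration are sections of $4L$ and $6L$, and they do not both vanish identically (see [Na88]). So $|kL|\ne\emptyset$ for $k=4$ or $k=6$.

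Since $\lceil(m-1)(1-1/n)\rceil=\lfloor m(1-1/n)\rfloor$, we have
$$K_S+\lceil(m-1)A\rceil=\lfloor mA\rfloor-L.$$
If $H^1(X,mK_X)\neq0$, this divisor has a non-zero section on $S^\circ$, hence on the normal surface $S$. Finally
$$\lfloor kmA\rfloor\ge k(\lfloor mA\rfloor-L)+kL,$$
so $P_{km}(X)>0$. ∎

**Proof of 5.1.** Suppose that $P_m(X)=0$ for all $m\in\mathcal I$. By (1.5), $q(S)=0$.

(1) Assume $q(X)=0$. Then $\chi(\mathcal O_X)\ge1$. By (5.2), the left side of (3.1) is $\le0$. Hence $\chi_m<0$, and so $H^1(X,mK_X)\ne0$, for some $m\in\{2,3,7,11\}$. By (5.2) again, $P_n(X)>0$ for some
$$n\in\{8,12,28,44\}\cup\{12,18,42,66\}\subset\mathcal I,$$
a contradiction.

(2) Assume $q(X)>0$, and let $\alpha:X\to\operatorname{Alb}(X)$ be the Albanese map. Since $q(S)=0$, it does not contract $F$. By rigidity of abelian subvarieties, the curves $\alpha(F)$ are translates of one elliptic curve $E$. The map $X\to\operatorname{Alb}(X)/E$ factors rationally through $S$, so it is constant. Thus $\operatorname{Alb}(X)=E$.

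Let $E'\to E$ be the isogeny corresponding to the image of $\pi_1(F)$ in $\pi_1(E)$, and let $G$ be its kernel. Then $X'=X\times_EE'$ is an étale $G$-cover of $X$. It is connected because $\pi_1(X)\to\pi_1(E)$ is surjective. The preimage of $F$ in $X'$ consists of $|G|$ curves, permuted simply transitively by $G$, and each of them maps isomorphically to $E'$.

Let $X'\to Y_1$ be the Stein factorisation of $X'\to S$. Then $X'\to E'\times Y_1$ is birational and $G$-equivariant, with $G$ acting on $E'$ by translations. The minimal model $Y$ of $Y_1$ is of general type, since $\kappa(X')=2$. The group $G$ acts on $Y$ by automorphisms, and
$$H^0(X,mK_X)=H^0(X',mK_{X'})^G\simeq H^0(Y,mK_Y)^G.$$
By Theorem 7.1 below, $P_{44}(X)>0$, a contradiction. ∎

## 6. Kähler threefolds

**Proof of 2.1.** A uniruled manifold has no non-zero pluricanonical forms. Conversely, suppose that $P_m(X)=0$ for all $m\in\mathcal I$. If $X$ is projective, then it is uniruled by (1.3.a–c), (4.1) and (5.1).

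In general we use Lin's theorem [Li17, Theorem 1.1]: every compact Kähler threefold has a deformation $\mathcal X\to\Delta$ in which the projective fibers are dense near the base point $0$. After resolving and shrinking the base, we may assume the following.

- $\Delta$ is a ball, and the family is smooth.
- The fibers carry Kähler forms $\omega_t$ depending smoothly on $t$ (Kodaira–Spencer).
- $P_m(X_t)=0$ for all $t\in\Delta$ and $m\in\mathcal I$. This follows from semicontinuity, since $\mathcal I$ is finite.

Choose $t_1$ with $X_{t_1}$ projective. By the projective case, $X_{t_1}$ is uniruled, so it carries a free rational curve $g:\mathbf P^1\to X_{t_1}$.

We pass to $X_0$ by Fujiki's method [Fu81]. The bundle $g^*T_{\mathcal X}$ is globally generated, so the deformations of $g$ sweep out an open subset of $\mathcal X$. Let $\mathcal C$ be the irreducible component of the relative cycle space of $\mathbf P^1\times\mathcal X\to\Delta$ which contains their graphs. Its general member is such a graph, so every member is a connected union of rational curves.

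All members have the same homology class. Hence their volumes, computed with $\omega_t$ and a Kähler form on $\mathbf P^1$, are bounded over compact subsets of $\Delta$. By Bishop's theorem, $\mathcal C$ is proper over $\Delta$. The locus in $\mathcal X$ swept out by $\mathcal C$ is therefore analytic. It contains an open set, so it equals $\mathcal X$. Each member has positive degree with respect to $\omega_t$, so its image in $X_t$ is not a point. Thus $X_0=X$ is covered by rational curves. ∎

**Proof of 2.2.** If $P_m>0$ and $m\mid n$, then $P_n>0$. So the condition is sufficient by (2.1). It is necessary by Example 1.2(1). The numbers in (ii) are the maximal elements of $\mathcal I$ under divisibility, and the number in (iii) is their least common multiple. ∎

**Proof of 2.3.** By (2.1), $X$ is uniruled, so (i) follows as in [CP00, 2.7 and 3.1]. In (ii) we have $h^{2,0}(X)=0$, so $X$ is projective. The base of its rational quotient is not uniruled [GHS03], has dimension at most $2$, and has $q=0$. If it were a surface, it would have $P_2=0$, contradicting Castelnuovo's criterion. So it is a point. ∎

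## 7. Invariant pluricanonical forms on surfaces

It remains to prove the result used in sect. 5. Xiao [Xi90] studied abelian automorphism groups through pluricanonical eigenvectors of equal character. We produce such eigenvectors by taking logarithmic derivatives.

**7.1 Theorem.** *Let $Y$ be a minimal surface of general type and $G$ a finite abelian group of automorphisms of $Y$. Then $H^0(Y,mK_Y)^G\ne0$ for all $m\ge44$.*

**7.2 Lemma.** *There are two algebraically independent $G$-invariant rational functions on $Y$, each of which is a quotient of two sections of $21K_Y$.*

**Proof.** The system $|5K_Y|$ defines a birational map [Bo73]. Choose a basis $s_0,\dots,s_r$ of $H^0(Y,5K_Y)$ consisting of eigenvectors of $G$, and put $y_i=s_i/s_0$. We may assume that $y_1,y_2$ are algebraically independent. The rational 1-forms $\eta_i=dy_i/y_i$ are closed and $G$-invariant. Write
$$\eta_i=v_i\eta_1+w_i\eta_2,\qquad v_i=\frac{\eta_i\wedge\eta_2}{\eta_1\wedge\eta_2},\quad w_i=\frac{\eta_1\wedge\eta_i}{\eta_1\wedge\eta_2}.$$
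These three 2-forms have at most simple poles, and the poles lie in the zero set of $s_0s_1s_2s_i$. After multiplication by this product they become sections of $21K_Y$. So the $G$-invariant functions $v_i,w_i$ are quotients of the required kind.

Suppose that no two of these functions are algebraically independent. We claim that $Y$ is covered by curves $\Gamma$ on which $\eta_1,\eta_2$ are linearly dependent over $\mathbf C$ and all $v_i,w_i$ are constant.

If all $v_i,w_i$ are constant on $Y$, take the level curves of $y_1$. Otherwise they generate a field of transcendence degree one. Let $t$ be a non-constant element of this field, and let $\Gamma$ be a component of a general level curve of $t$. Every element of the field is constant on $\Gamma$. This includes the derivatives $v_i'=dv_i/dt$ and $w_i'=dw_i/dt$. From $d\eta_i=0$ we get
$$dt\wedge(v_i'\eta_1+w_i'\eta_2)=0,$$
so $v_i'\eta_1+w_i'\eta_2$ vanishes on $\Gamma$. For some $i$ we have $(v_i',w_i')\ne(0,0)$, and the claim follows.

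Thus the forms $\eta_i|_\Gamma$ span a space of dimension at most one. Taking residues on the normalisation of $\Gamma$, we see that the divisors of the functions $y_i|_\Gamma$ generate a lattice of rank at most one. Up to constants, the $y_i|_\Gamma$ are therefore powers of a single function. For general $\Gamma$ they generate its function field, so $\Gamma$ is rational. This is impossible on a surface of general type. ∎

**Proof of 7.1.** Let $\phi_i=\sigma_i/\tau_i$, $i=1,2$, be the functions of (7.2), with $\sigma_i,\tau_i\in H^0(Y,21K_Y)$. Choose $p\in Y$ general. Then its orbit $Gp$ is free, the $\tau_i$ do not vanish on it, and $(\phi_1,\phi_2)$ is étale at each of its points.

Let $\mathfrak a\subset\mathcal O_Y$ be the ideal generated by the two sections $\sigma_i-\phi_i(p)\tau_i$. Near each $z\in Gp$ it equals the maximal ideal $\mathfrak m_z$. So the multiplier ideal $\mathcal J=\mathcal J(\mathfrak a^2)$ also equals $\mathfrak m_z$ near $z$.

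The sheaf $\mathfrak a\otimes\mathcal O(21K_Y)$ is globally generated, and $(m-1)K_Y-42K_Y$ is nef and big for $m\ge44$. Nadel's vanishing theorem [La04, §9.4] gives $H^1(Y,\mathcal O(mK_Y)\otimes\mathcal J)=0$. Hence the evaluation map
$$H^0(Y,mK_Y)\longrightarrow\bigoplus_{z\in Gp}\mathcal O(mK_Y)|_z$$
is surjective. It is $G$-equivariant, and its target is the regular representation of $G$. So there is a non-zero invariant section. ∎
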